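\documentclass{amsart}

\usepackage[hidelinks]{hyperref}
\usepackage{amssymb,amsmath,mathtools}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\wedges}{\wedge \cdots \wedge}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\title{Calibrated geometries beyond special holonomy}
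\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct calibrations with constant coefficients whose calibrated submanifolds are as plentiful as complex submanifolds, yet belong to none of the geometries associated with special holonomy. For every $k \geq 2$, a single $2k$-form calibrates the Veronese images of all complex $k$-dimensional submanifolds of $\C^n$ with respect to an inner product that is not Hermitian. In particular, every Stein manifold of dimension at least two has a proper calibrated embedding that is holomorphic for no orthogonal complex structure. In degree three we give examples of arbitrarily high codimension, show that every compact real algebraic set is the set of planes calibrated by some form, and deduce that the existence of closed calibrated submanifolds in flat tori is undecidable.
\end{abstract}

\maketitle

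\section{Introduction}

A $p$-form $\phi$ on a Euclidean space is a calibration if its restriction to every oriented $p$-plane is at most the volume form. The planes where equality holds make up the face of $\phi$. A submanifold whose tangent planes lie in the face is called calibrated, and it minimizes volume among all currents with the same boundary. In this paper all calibrations have constant coefficients. They are the infinitesimal models for continuous calibrations on Riemannian manifolds.

The calibrated geometries of Harvey and Lawson \cite{HL} are those of complex, special Lagrangian, associative, coassociative and Cayley submanifolds. Each comes from a special holonomy group. We call a submanifold \emph{classical} if it is locally congruent to an orthogonal product of affine spaces and submanifolds of these five kinds, the ambient space being enlarged or reduced as needed. By the normal form for $2$-forms, calibrated submanifolds of dimension or codimension at most two are classical.

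Calibrations are abundant, but a basic problem of the subject is to find those that have many calibrated submanifolds. This problem is commonly viewed as a counterpart of the classification of holonomy groups, see \cite[\S6.3]{J} and \cite[\S2]{Lo}. It has been pursued by classifying faces in low dimensions \cite{DH1,M,HM,DHM}, and by studying invariant and spinorial forms \cite{BH,DH2,R}. A recent example is the extension of the K\"ahler and special Lagrangian forms on $\R^{16}$ with which Z\"ust \cite{Zu} answered Federer's product question for the comass. Individual non-classical examples are known. One that goes back to Bryant is the cone of singular elements in $\mathfrak{su}(3)$, which is calibrated by the dual of the Cartan form.

We show that there are non-classical geometries as rich as complex geometry itself. Fix integers $n \geq k \geq 2$ and $m \geq 2k+2$. Let $V \coloneqq \Sym^m \C^n$ carry any Hermitian product $H$, and let
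\[
\nu \colon \C^n \setminus \{0\} \to V, \qquad \nu(z) \coloneqq z^m,
\]
be the Veronese immersion. A small symmetric complex bilinear form $q$ on $V$ defines the Euclidean inner product
\[
g_q \coloneqq \Re(H + q),
\]
for which multiplication by $\bi$ is orthogonal only if $q = 0$. Let $\mathfrak a$ be the ideal generated by the polynomials $w_iz_j - w_jz_i$, and let $\cQ$ be the space of those $q$ for which the polynomial $q(w^m,z^m)$ lies in $\mathfrak a^{2k+1}$. For even $m$ and a skew form $\sigma$ on $\C^n$, an example is given by $q(w^m,z^m) = \sigma(w,z)^m$.

\begin{Thm}
	\label{thm:main}
For every sufficiently small $q \in \cQ$ there is a calibration $\Phi$ of degree $2k$ on $(V,g_q)$ with the following properties. Let $M \subset \C^n \setminus \{0\}$ be any connected complex submanifold of complex dimension $k$.
\begin{enumerate}
	\item $\nu(M)$ is calibrated by $\Phi$, and its induced metric does not depend on $q$.
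	\item Unless $q(w^m,z^m) = 0$ for all $w,z \in M$, no open part of $\nu(M)$ is classical. More precisely, such a part is not a nontrivial orthogonal product, it is holomorphic for no orthogonal complex structure, and its affine span has real dimension at least $6k$.
\end{enumerate}
With $N \coloneqq \dim_\C V$, the space $\cQ$ has codimension at most $C(n,k)N$ in the $\frac12 N(N+1)$-dimensional space of all symmetric forms.
\end{Thm}

Thus the submanifolds calibrated by the one form $\Phi$ depend on $n-k$ arbitrary holomorphic functions of $k$ variables, and $n$ can be as large as we like. By the last statement, for large $m$ the inner product may be deformed in all but a vanishing proportion of the possible directions.

\begin{Cor}
	\label{cor:examples}
Every connected Stein manifold of complex dimension at least two has a proper embedding in a Euclidean space as a calibrated submanifold that is not classical. Every connected projective manifold of positive dimension carries a circle bundle which is the link of a calibrated cone that is not classical. In both cases the examples are arbitrarily small isometric deformations of holomorphic ones.
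\end{Cor}

In particular, the rigidity theorem of Calabi \cite{C} for holomorphic isometric immersions fails within the larger class of calibrated immersions. The smallest case of Theorem~\ref{thm:main}, $n=k=2$ and $m=6$, gives cones over $S^3/\Z_6$ in $\R^{14}$.

The minimality of these submanifolds is not new. They are minimal real K\"ahler submanifolds in the sense of Dajczer and Gromoll \cite{DG}. Furuhata \cite{Fu} parametrized such immersions by complex matrices, and Arezzo, Pirola and Solci \cite{APS} constructed non-holomorphic ones for every affine manifold from quadratic forms that vanish on the tangent planes. For curves in tori, Arezzo and Micallef \cite{AM} used the same kind of deformation to obtain stable minimal surfaces. What is new here is the calibration. Its existence is much stronger than minimality or even area minimization: many cones that are minimizing by Lawlor's criterion \cite{La} have no calibration with constant coefficients \cite{Zh}.

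Theorem~\ref{thm:main} rests on an exact criterion. Let $q$ be any symmetric form on $V = \C^N$, and let $\chi \colon \ext^{k-1}_\C V \to \ext^{k+1}_\C V$ be a linear map between spaces of complex multilinear alternating forms. We call a complex $k$-plane $L \subset V$ \emph{admissible} for $(q,\chi)$ if
\begin{equation}
	\label{eq:admissible}
\iota_x \chi(\alpha) = q(x,\cdot) \wedge \alpha \quad \text{on } L \qquad \text{for all } x \in V,\ \alpha \in \ext^{k-1}_\C V .
\end{equation}

\begin{Thm}
	\label{thm:criterion}
Let $1 \leq k < N$.
\begin{enumerate}
	\item There is $\varepsilon_0(N,k) > 0$ such that, if $|q|, |\chi| \leq 1$ and $0 < \varepsilon \leq \varepsilon_0$, then the admissible planes form the face of a calibration on $(V,g_{\varepsilon q})$. Moreover, $q$ vanishes on each of them.
	\item Conversely, let $M \subset V$ be a connected complex $k$-dimensional submanifold on whose tangent planes $q$ vanishes. If $M$ is calibrated in $(V,g_{\varepsilon q})$ for some $\varepsilon > 0$, then there is a $\chi$ for which all its tangent planes are admissible.
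\end{enumerate}
\end{Thm}

For $k=1$, condition \eqref{eq:admissible} equates a skew form with a symmetric one, so $q$ must vanish on the span of the admissible planes. The point of Theorem~\ref{thm:main} is that this obstruction disappears for $k \geq 2$.

Non-classical geometries already occur in degree three. On $\Im\bH \oplus \bH^r$ define
\begin{multline}
	\label{eq:threeform}
\phi_r\bigl((x_1,u_1),(x_2,u_2),(x_3,u_3)\bigr) \\
\coloneqq \det(x_1,x_2,x_3) + \langle u_2x_1,u_3\rangle + \langle u_3x_2,u_1\rangle + \langle u_1x_3,u_2\rangle .
\end{multline}
This form is closely related to the hyperk\"ahler $4$-forms of \cite{BH}, and $\phi_1$ is an associative calibration. For $r=1$ the following submanifolds are instances of the bundle construction of Ionel, Karigiannis and Min-Oo \cite{IKM}.

\begin{Thm}
	\label{thm:ruled}
The form $\phi_r$ is a calibration. Let $F$ be a holomorphic map from a domain in $\C$ to $\C^r$ such that $F''$ has no zero, and put $y(s) \coloneqq (1+s\bj)^{-1}\bi\,(1+s\bj)$. Then
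\begin{equation}
	\label{eq:ruled}
(t,s) \mapsto \bigl(t\,y(s),\ F'(s) + (sF'(s) - F(s))\bj\bigr), \qquad t \in \R,
\end{equation}
is a calibrated immersion. It is not classical if $r \geq 2$ and the $2r$ functions $F_l''$, $sF_l''$ are linearly independent over $\C$.
\end{Thm}

Our last theorem concerns the faces themselves. In degree two they are complex projective spaces. In degree three they are classified up to $\R^7$ in \cite{DH1,M,HM}. Every face is a compact real algebraic set, and in high dimensions there is no further restriction on its isomorphism type.

\begin{Thm}
	\label{thm:faces}
Every nonempty compact real algebraic set is biregularly isomorphic to the face of a calibration of degree three.
\end{Thm}

Together with the negative solution of Hilbert's tenth problem over $\Q$ \cite{O,BB}, the construction has the following consequence.

\begin{Cor}
	\label{cor:undecidable}
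No algorithm decides, given $d$ and a $3$-form on $\R^d$ of comass one with rational coefficients, whether it calibrates a nonempty closed submanifold of $\R^d/\Z^d$.
\end{Cor}

The submanifolds in Theorem~\ref{thm:main} remain complex analytic for the original complex structure of $V$, which is no longer orthogonal. The method therefore gives no irreducible examples in odd degrees above three. We also do not know whether every three-dimensional calibrated cone with connected smooth link is classical.

\section{Preliminaries}

\subsection{Exterior algebras}

As in \cite[\S1]{F}, $\ext^p X$ denotes the real $p$-forms on a Euclidean space $X$. We write $\bG(X,p)$ for the manifold of unit simple $p$-vectors. Its tangent space at $\xi$ consists of the linear maps $u$ from the plane of $\xi$ to its orthogonal complement, with the Hilbert--Schmidt norm. If $g$ is a second inner product on $X$, then $\phi$ is a calibration on $(X,g)$ precisely when $\phi(\xi) \leq |\xi|_g$ for all $\xi \in \bG(X,p)$. If it calibrates the plane with oriented $g$-orthonormal basis $e_1, \dots, e_p$, then differentiating this inequality gives the first cousin principle
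\begin{equation}
	\label{eq:cousin}
\phi(x,e_2,\dots,e_p) = g(x,e_1) \qquad \text{for all } x \in X .
\end{equation}

On $V = \C^N$ with unitary coordinates $Z_1, \dots, Z_N$, write $H = \langle\cdot,\cdot\rangle + \bi\omega$. Then
\begin{equation}
	\label{eq:kaehler}
\omega_j \coloneqq \tfrac{1}{j!}\omega^j = c_j \sum_{|I| = j} Z_I \wedge \bar Z_I, \qquad c_j \coloneqq 2^{-j}\,\bi^{j^2},
\end{equation}
where $I$ runs over increasing multi-indices. By Wirtinger's inequality \cite[\S1.8.2]{F}, $\omega_k$ is a calibration whose face is the set of complex $k$-planes. Let $L$ be such a plane, with unitary basis $e_1, \dots, e_k$, and let $\xi_u \in \bG(V,2k)$ be the graph of a real linear map $u \colon L \to L^\perp$. The form $\omega$ pulls back to $\omega + u^*\omega$ on $L$, and the volume factor is $1 + \frac12|u|^2 + O(|u|^4)$. Hence
\begin{equation}
	\label{eq:hessian}
1 - \omega_k(\xi_u) = \tfrac12 \sum_{j=1}^k |u(\bi e_j) - \bi u(e_j)|^2 + O(|u|^4).
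\end{equation}
The normal space of the face consists of the antilinear maps $u$, and on it this quadratic form is positive definite.

We also use polarization: if $a_s, b_s$ are holomorphic functions on a domain and $\sum_s a_s \bar b_s = 0$, then $\sum_s a_s(t)\overline{b_s(t')} = 0$ for all $t,t'$.

\subsection{Perturbation of minima}

\begin{Lem}
	\label{lem:perturbation}
Let $f_0 \geq 0$ be a smooth function on a closed Riemannian manifold. Assume that its zero set $\Sigma$ is a submanifold and that its Hessian is positive definite on the normal spaces of $\Sigma$. Then there are $\delta,c > 0$ such that every $f$ sufficiently close to $f_0$ in $C^2$ has the following properties.
\begin{enumerate}
	\item $f$ is positive at all points at distance at least $\delta$ from $\Sigma$.
	\item For $\xi \in \Sigma$, the function $u \mapsto f(\exp_\xi u)$ is strictly convex on the closed $\delta$-ball of the normal space, and on this ball
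	\[
	f(\exp_\xi u) \geq f(\xi) - \tfrac{1}{4c}|\nabla^\perp f(\xi)|^2 + c|u|^2 .
	\]
\end{enumerate}
\end{Lem}

\begin{proof}
By compactness we can choose $\delta$ and $c$ so that $u \mapsto f_0(\exp_\xi u)$ has Hessian at least $5c$ on all these balls. Away from the $\delta$-neighborhood of $\Sigma$, the function $f_0$ has a positive lower bound. For $f$ close to $f_0$ we obtain (1), and the Hessian on the balls is at least $4c$. Taylor's formula gives $f(\exp_\xi u) \geq f(\xi) - |\nabla^\perp f(\xi)||u| + 2c|u|^2$, which implies (2).
\end{proof}

\subsection{Polynomial forms}

Let $\cP_e$ be the space of homogeneous polynomials of degree $e$ on $\C^n$, and let $R$ be the Euler vector field. The Wronskian of $k$ polynomials is the $(k-1)$-form
\[
W(h_1,\dots,h_k) \coloneqq \sum_{i=1}^k (-1)^{i-1} h_i\, dh_1 \wedges \widehat{dh_i} \wedges dh_k .
\]
Where $h_1 \neq 0$ it equals $h_1^k\, d(h_2/h_1) \wedges d(h_k/h_1)$. Therefore, for any polynomial $s$,
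\begin{equation}
	\label{eq:wronskian}
\begin{gathered}
W(sh_1,\dots,sh_k) = s^k\, W(h_1,\dots,h_k), \\
dW(h_1,\dots,h_k) = k\, dh_1 \wedges dh_k ,
\end{gathered}
\end{equation}
and $\iota_R W(h_1,\dots,h_k) = 0$ if all $h_i$ lie in the same $\cP_e$.

\begin{Lem}
	\label{lem:span}
Let $n \geq k \geq 2$ and $e \geq 1$. Every holomorphic $(k-1)$-form $\beta$ with coefficients in $\cP_{ke-k+1}$ and $\iota_R\beta = 0$ is a linear combination of Wronskians of elements of $\cP_e$.
\end{Lem}

\begin{proof}
By Pieri's rule \cite[\S6.1]{FH}, the $\mathrm{GL}(n,\C)$-module $\cP_{ke-k+1} \otimes \ext_\C^{k-1}\C^n$ has two irreducible summands. The kernel of $\iota_R$ is a proper submodule. It contains the span of the Wronskians, which is a submodule and is nonzero because $W(z_1^e,\dots,z_k^e) \neq 0$. So the two coincide.
\end{proof}

The vectors $z^m$ span $V = \Sym^m\C^n$. We identify $\gamma \in \ext^p_\C V$ with the polynomial $\gamma(z_1^m,\dots,z_p^m)$ in the vector variables $z_1, \dots, z_p \in \C^n$, which we denote by $\gamma[z_1,\dots,z_p]$. The polynomials obtained in this way are exactly those that are alternating and homogeneous of degree $m$ in each variable. In particular $V^* = \cP_m$, and $h_1 \wedges h_p$ corresponds to $\det(h_a(z_b))$. The pullback by $\nu$ is
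\begin{equation}
	\label{eq:pullback}
(\nu^*\gamma)_z(a_1,\dots,a_p) = \partial_{t_1} \cdots \partial_{t_p} \gamma[z + t_1a_1,\dots,z + t_pa_p] \big|_{t=0} ,
\end{equation}
and $\nu^*(h_1 \wedges h_p) = dh_1 \wedges dh_p$.

\section{Deformations of the K\"ahler calibration}

In this section we prove Theorem~\ref{thm:criterion}. Write $q_x \coloneqq q(x,\cdot)$ and
\[
D(x,\alpha) \coloneqq \iota_x\chi(\alpha) - q_x \wedge \alpha \in \ext^k_\C V .
\]
This expression is complex bilinear in $(x,\alpha)$. With the unitary basis $b_1, \dots, b_N$ dual to the $Z_j$, define the real $2k$-forms
\begin{align*}
\Psi & \coloneqq \Im\Bigl(c_{k-1}\sum_{|I|=k-1} \chi(Z_I) \wedge \bar Z_I\Bigr), \\
\Pi & \coloneqq c_k \sum_{j=1}^N \sum_{|I|=k-1} D(b_j,Z_I) \wedge \overline{D(b_j,Z_I)} .
\end{align*}
The calibration will be
\begin{equation}
	\label{eq:Phi}
\Phi \coloneqq \omega_k + \varepsilon\Psi - \varepsilon\Pi .
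\end{equation}
The term $\Psi$ compensates the first variation of the new volume at the admissible planes, and $\Pi$ lowers the value on all other complex planes.

Let $\Sigma \subset \bG(V,2k)$ be the set of complex $k$-planes. If $\xi \in \Sigma$ has unitary basis $e_1, \dots, e_k$, then $\Psi(\xi) = 0$ and
\[
\Pi(\xi) = \sum_{j,I} |D(b_j,Z_I)(e_1,\dots,e_k)|^2 \eqqcolon \rho(\xi)^2 .
\]
Thus $\rho(\xi) = 0$ if and only if $\xi$ is admissible. Below, $C$ and the constants implicit in $O(\cdot)$ depend only on $N$ and $k$.

\begin{Lem}
	\label{lem:estimates}
Let $|q|,|\chi| \leq 1$, let $\varepsilon > 0$ be small, and define $f(\xi) \coloneqq |\xi|_{g_{\varepsilon q}} - \Phi(\xi)$ on $\bG(V,2k)$. If $\xi \in \Sigma$ has underlying plane $L$, then
\[
\bigl|q|_{L \times L}\bigr| \leq C\rho(\xi), \qquad f(\xi) = \bigl(\varepsilon + O(\varepsilon^2)\bigr)\rho(\xi)^2, \qquad |\nabla^\perp f(\xi)| \leq C\varepsilon\rho(\xi) .
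\]
\end{Lem}

\begin{proof}
Put $\rho \coloneqq \rho(\xi)$. Every form $\chi(\alpha)$ vanishes on $L$, since it has type $(k+1,0)$. For $x \in L$ we therefore have $D(x,\alpha) = -q_x \wedge \alpha$ on $L$. Given a unit vector $e \in L$, extend it to a unitary basis $e,e_2,\dots,e_k$ of $L$ and let $\alpha$ be dual to $e_2 \wedges e_k$. This yields $|q(x,e)| \leq C\rho|x|$, which is the first estimate.

For any $\eta \in \bG(V,2k)$, let $S_\eta$ be the matrix of $\Re q$ in an orthonormal basis of $\eta$, so that
\[
|\eta|_{g_{\varepsilon q}} = \det(1 + \varepsilon S_\eta)^{1/2} .
\]
We have $|S_\xi| \leq C\rho$, and $\tr S_\xi = 0$ because $q(\bi e,\bi e) = -q(e,e)$. Hence $|\xi|_{g_{\varepsilon q}} = 1 + O(\varepsilon^2\rho^2)$. Since $\Phi(\xi) = 1 - \varepsilon\rho^2$, the second estimate follows.

For the third, let $e \in L$ and $x \in L^\perp$ be unit vectors. Write $\xi = e \wedge \bi e \wedge \xi'$, where $\xi'$ is the complex plane orthogonal to $e$ in $L$, and consider
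\[
\xi_t \coloneqq (e\cos t + x \sin t) \wedge \bi e \wedge \xi' .
\]
The velocities at $t=0$ of such curves contain an orthonormal basis of the tangent space at $\xi$. At $t = 0$ the derivative $\dot S$ of $S_{\xi_t}$ is bounded and has trace $2\Re q(x,e)$. Consequently,
\begin{equation}
	\label{eq:volume_variation}
\frac{d}{dt}\Big|_{t=0} |\xi_t|_{g_{\varepsilon q}} = \tfrac{\varepsilon}{2}\,|\xi|_{g_{\varepsilon q}} \tr\bigl((1+\varepsilon S_\xi)^{-1}\dot S\bigr) = \varepsilon \Re q(x,e) + O(\varepsilon^2\rho) .
\end{equation}
Since $\chi(Z_I)$ vanishes on $L$, \eqref{eq:kaehler} gives, as forms on $L$,
\[
\iota_x\Psi = \Im\Bigl(c_{k-1}\sum_I \iota_x\chi(Z_I) \wedge \bar Z_I\Bigr) = \Im(q_x) \wedge \omega_{k-1} + O(\rho) .
\]
Evaluation on $\bi e \wedge \xi'$ shows that
\begin{equation}
	\label{eq:Psi_variation}
\frac{d}{dt}\Big|_{t=0} \Psi(\xi_t) = \Im q(x,\bi e) + O(\rho) = \Re q(x,e) + O(\rho) .
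\end{equation}
By \eqref{eq:volume_variation} and \eqref{eq:Psi_variation}, the gradient of $|\cdot|_{g_{\varepsilon q}} - \varepsilon\Psi$ at $\xi$ is $O(\varepsilon\rho)$.

The remaining terms $\omega_k$ and $\Pi$ have type $(k,k)$, so they are invariant under multiplication by $\bi$. This isometry of $\bG(V,2k)$ fixes $\xi$ and acts on tangent vectors by $u \mapsto \bi u \bi^{-1}$, hence as $-1$ on the normal space of $\Sigma$. The normal derivatives of $\omega_k$ and $\Pi$ therefore vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
(1) By \eqref{eq:hessian}, Lemma~\ref{lem:perturbation} applies to $f_0 \coloneqq 1 - \omega_k$. The function $f$ of Lemma~\ref{lem:estimates} satisfies $\|f - f_0\|_{C^2} = O(\varepsilon)$. For small $\varepsilon$ it is thus positive outside the $\delta$-neighborhood of $\Sigma$, while inside this neighborhood
\[
f(\exp_\xi u) \geq (\varepsilon - C\varepsilon^2)\rho(\xi)^2 + c|u|^2 .
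\]
If $C\varepsilon < 1$, then $f \geq 0$, and $f$ can vanish only at admissible planes. By Lemma~\ref{lem:estimates}, both $f$ and $q$ do vanish there.

(2) Let $\phi$ calibrate $M$. On a tangent plane $L$ the inner product $g_{\varepsilon q}$ agrees with $\langle\cdot,\cdot\rangle$. In the notation used above, \eqref{eq:cousin} reads
\[
\phi(x \wedge \bi e \wedge \xi') = \langle x,e\rangle + \varepsilon\Re q(x,e) \qquad \text{for all } x \in V .
\]
The multivectors $\bi e \wedge \xi'$ span the $(2k-1)$-vectors of $L$, so
\[
\iota_x\phi = (\iota_x\omega + \varepsilon\Im q_x) \wedge \omega_{k-1} \quad \text{on } M .
\]
We compare the parts that have type $(k,k-1)$ and are complex linear in $x$. On the right this part is $\frac{\varepsilon}{2\bi}\, q_x \wedge \omega_{k-1}$. On the left only the $(k+1,k-1)$-component of $\phi$ contributes. We define $\chi$ by writing this component as $\frac{\varepsilon}{2\bi}c_{k-1}\sum_I \chi(Z_I) \wedge \bar Z_I$. Then
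\[
\sum_I D(x,Z_I) \wedge \bar Z_I = 0 \quad \text{on } M .
\]
In this sum the $Z_I$ may be replaced by any unitary basis $(\alpha_s)$ of $\ext^{k-1}_\C V$. Choose one such that the pullbacks to $M$ of $\alpha_1, \dots, \alpha_l$ are linearly independent and those of the other $\alpha_s$ vanish. Polarization shows that $D(x,\alpha_s) = 0$ on $M$ for $s \leq l$. For $s > l$ the same holds once we redefine $\chi(\alpha_s) \coloneqq 0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We return to $V = \Sym^m\C^n$, with $n \geq k \geq 2$ and $m \geq 2k+2$. The main step is to solve \eqref{eq:admissible} along the whole Veronese cone. It is easy to find a tensor with the required contractions. The difficulty is to make it alternating, and we do this by arranging that the terms created by alternation vanish to high order on the diagonal.

\begin{Prop}
	\label{prop:solution}
Let $Q(w,z) \in \mathfrak a^{2k+1}$ be homogeneous of degree $m$ in $w$ and in $z$, and let $f_2, \dots, f_k \in \cP_m$. Then there is $\gamma \in \ext^{k+1}_\C V$ such that
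\[
\nu^*(\iota_{w^m}\gamma) = dQ(w,\cdot) \wedge df_2 \wedges df_k \qquad \text{for all } w \in \C^n .
\]
\end{Prop}

\begin{proof}
The ideal $\mathfrak a^{2k+1}$ is generated by the powers $\sigma(w,z)^{2k+1}$ of skew forms $\sigma$. The assertion is linear in $Q$, so we may assume that $Q$ is divisible by one such power. Put $s \coloneqq \sigma(w,\cdot)$. Both $Q(w,\cdot)$ and its differential are divisible by $s^{2k}$, and thus
\[
W(Q(w,\cdot),f_2,\dots,f_k) = s^{2k}\beta_w .
\]
Here $\beta_w$ is a $(k-1)$-form in $z$ with $\iota_R\beta_w = 0$. Its coefficients are polynomials, homogeneous of degree $m-2k$ in $w$ and of degree $k(m-2)-k+1$ in $z$. Applying Lemma~\ref{lem:span} to the coefficient of each monomial in $w$, we find $p_j \in \cP_{m-2k}$ and $h_{j1},\dots,h_{jk} \in \cP_{m-2}$ with
\[
\beta_w = \sum_j p_j(w)\, W(h_{j1},\dots,h_{jk}) .
\]
By \eqref{eq:wronskian} the factor $s^{2k}$ can be distributed evenly over the $k$ arguments. Taking exterior derivatives then gives
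\begin{equation}
	\label{eq:distributed}
dQ(w,\cdot) \wedge df_2 \wedges df_k = \sum_j p_j(w)\, d(s^2h_{j1}) \wedges d(s^2h_{jk}) .
\end{equation}

Define
\[
Y(w;z_1,\dots,z_k) \coloneqq \prod_{i=1}^k \sigma(w,z_i)^2 \cdot \sum_j p_j(w) \det\bigl(h_{ja}(z_b)\bigr)_{a,b} .
\]
This polynomial is homogeneous of degree $m$ in each of its $k+1$ variables and alternating in the last $k$. Hence
\[
\gamma[z_0,\dots,z_k] \coloneqq \sum_{i=0}^k (-1)^i\, Y(z_i;z_0,\dots,\widehat{z_i},\dots,z_k)
\]
defines an element of $\ext^{k+1}_\C V$. The form $\iota_{w^m}\gamma$ is obtained by setting $z_0 = w$. The term with $i=0$ is then the $k$-form $\sum_j p_j(w)\,(s^2h_{j1}) \wedges (s^2h_{jk})$ on $V$, whose pullback is \eqref{eq:distributed}.

Let $T$ be the sum of the terms with $i \geq 1$, and substitute $z_i = z + t_ia_i$. By \eqref{eq:pullback} it remains to show that $T = O(|t|^{k+1})$. The $i$th term contains the factors $\sigma(z_i,z_l)^2$ for $1 \leq l \leq k$, $l \neq i$, and each of these is $O(|t|^2)$. So $T = O(|t|^{2k-2})$, which suffices for $k \geq 3$. If $k=2$, then
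\[
T = Y(z_2;w,z_1) - Y(z_1;w,z_2)
\]
is the product of $\sigma(z_1,z_2)^2$ with a polynomial that is alternating in $(z_1,z_2)$. The latter vanishes for $z_1 = z_2$, so $T = O(|t|^3)$.
\end{proof}

To distinguish $\nu(M)$ from the classical submanifolds we need two lemmas. We regard $V$ as a subspace of the symmetric algebra of $\C^n$. The tangent plane of $\nu(M)$ at $z^m$ is then $z^{m-1}T_zM$. Let $U$ be the span of all these planes. It is a complex subspace, parallel to the affine span of $\nu(M)$. By analyticity it does not change when $M$ is replaced by a nonempty open subset.

\begin{Lem}
	\label{lem:three_points}
If $z_1,z_2,z_3 \in \C^n$ are pairwise linearly independent, then the sum of the spaces $z_i^{m-1}\C^n$ is direct. In particular, $\dim_\C U \geq 3k$.
\end{Lem}

\begin{proof}
A linear functional $\ell$ on $\C^n$ extends to a derivation $\partial_\ell$ of the symmetric algebra, and
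\[
\partial_\ell(z^ja) = z^{j-1}\bigl(j\ell(z)a + \ell(a)z\bigr) \qquad \text{for } j \geq 1 .
\]
If $\ell(z) = 0$, then $\partial_\ell^2$ annihilates $z^j\C^n$. If $\ell(z) \neq 0$, then $\partial_\ell$ maps $z^j\C^n$ injectively to $z^{j-1}\C^n$. For $i = 2,3$ choose $\ell_i$ with $\ell_i(z_i) = 0 \neq \ell_i(z_1)$. Since $m \geq 5$, the operator $\partial_{\ell_2}^2\partial_{\ell_3}^2$ is injective on the first of the three spaces and zero on the other two. Permuting the indices proves directness. As $k \geq 2$, three such points exist in $M$.
\end{proof}

\begin{Lem}
	\label{lem:scalars}
A real linear map $A \colon U \to U$ that preserves every tangent plane of $\nu(M)$ is multiplication by a complex number.
\end{Lem}

\begin{proof}
The complex linear part $A'$ and the antilinear part $A''$ of $A$ also preserve the tangent planes. Let $z(t)$ be a local holomorphic parametrization of $M$ and put $x(t) \coloneqq z(t)^m$. In the complex exterior algebra of $V$ we have
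\[
A''\partial_jx(t) \wedge \partial_1x(t) \wedges \partial_kx(t) = 0 ,
\]
and the first factor is antiholomorphic in $t$. By polarization, $A''\partial_jx(t')$ lies in the tangent plane at $x(t)$ for all $t,t'$. Lemma~\ref{lem:three_points} forces it to vanish. Thus $A'' = 0$.

Write $A'(z^{m-1}a) = z^{m-1}B_za$ for $a \in T_zM$, where $B_z$ is an endomorphism of $T_zM$. Differentiation gives
\[
A'\partial_l\partial_jx \equiv m(m-1)\, z^{m-2}\, \partial_lz \cdot B_z\partial_jz \mod z^{m-1}\C^n .
\]
The left-hand side is symmetric in $j$ and $l$. Therefore
\begin{equation}
	\label{eq:symmetry}
a \cdot B_zb = b \cdot B_za \quad \text{in } \Sym^2(\C^n/\C z) \qquad \text{for } a,b \in T_zM .
\end{equation}
Suppose that $z \notin T_zM$ at some point, and hence on a connected open set. There $T_zM$ injects into $\C^n/\C z$. Since $k \geq 2$, unique factorization and \eqref{eq:symmetry} show that $B_z$ is a scalar. This scalar is an eigenvalue of $A'$ and depends continuously on $z$, so it is constant. Hence $A'$ is a scalar on $U$.

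Otherwise $z \in T_zM$ everywhere. Taking $b = z$ and $a \notin \C z$ in \eqref{eq:symmetry} gives $B_zz \in \C z$. The vectors $z^m$, $z \in M$, are then eigenvectors of $A'$, again with constant eigenvalue, and they span $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:solution} to $Q(w,z) = q(w^m,z^m)$, as $q$ runs through a basis of $\cQ$ and $\alpha = f_2 \wedges f_k$ through a basis of $\ext^{k-1}_\C V$. Extending bilinearly, we obtain maps $\chi_q$ that depend linearly on $q \in \cQ$ and satisfy
\[
\nu^*\bigl(\iota_x\chi_q(\alpha) - q_x \wedge \alpha\bigr) = 0
\]
for $x = w^m$, and hence for all $x \in V$. Thus every complex $k$-plane tangent to $\nu$ is admissible for $(q,\chi_q)$. Choose $C_0 \geq 1$ with $|\chi_q| \leq C_0|q|$. For small $q \neq 0$, statement (1) follows from Theorem~\ref{thm:criterion} applied to $(q/\varepsilon,\chi_q/\varepsilon)$ with $\varepsilon = C_0|q|$. For $q=0$ take $\Phi = \omega_k$.

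Now assume that $q(w^m,z^m) \neq 0$ for some $w,z \in M$. The vector $x \coloneqq w^m - z^m$ lies in $U$, and $q(x,x) = -2q(w^m,z^m) \neq 0$. So multiplication by $\bi$ is not $g_q$-orthogonal on $U$. A complex structure for which an open part of $\nu(M)$ is holomorphic preserves $U$, and by Lemma~\ref{lem:scalars} it equals $\pm\bi$ there. It is therefore not orthogonal. A nontrivial product decomposition would give a nontrivial projection of $U$ that preserves the tangent planes, which Lemma~\ref{lem:scalars} also excludes. Finally, $\dim_\R U \geq 6k$ by Lemma~\ref{lem:three_points}, whereas an affine, special Lagrangian, coassociative or Cayley submanifold of dimension $2k$ spans at most $4k$ dimensions. This proves (2).

It remains to estimate the codimension of $\cQ$. By Pieri's rule, $\cP_m \otimes \cP_m$ is the sum of the irreducible modules with partitions $(2m-j,j)$ for $0 \leq j \leq m$. The $j$th summand is generated by
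\[
(w_1z_2 - w_2z_1)^j(w_1z_1)^{m-j},
\]
so it lies in $\mathfrak a^j$. It also occurs in $\cP_{2m-j} \otimes \cP_j$, so its dimension is at most $2^{n-1}N\dim\cP_j$. Summing over $j \leq 2k$ gives the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
A Stein manifold embeds properly in some $\C^{n-1}$, and we may assume that the image lies in no affine hyperplane. Identify $\C^{n-1}$ with $\{z_1 = 1\} \subset \C^n$ and let $M$ be the image. On this hyperplane $\nu$ is a proper embedding.

For a projective manifold $P$, let $M \subset \C^n \setminus \{0\}$ be the cone over a linearly nondegenerate embedding. Then $\nu(M)$ is the cone over the Veronese re-embedding of $P$, and its link is a circle bundle over $P$.

In both cases $M$ spans $\C^n$, so a nonzero skew form $\sigma$ does not vanish identically on $M \times M$. Apply Theorem~\ref{thm:main} with $m = 2k+2$ and $q(w^m,z^m) = t\,\sigma(w,z)^m$ for small $t \neq 0$.
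\end{proof}

\section{Calibrations of degree three}

\subsection{Ruled submanifolds}

\begin{proof}[Proof of Theorem~\ref{thm:ruled}]
For $u,w \in \bH^r$ write $\bar uw \coloneqq \sum_l \bar u_lw_l$. If $a = (x,u)$ and $b = (y,w)$, then by \eqref{eq:threeform} the functional $\phi_r(a,b,\cdot)$ is represented by the vector
\[
a \times b \coloneqq \bigl(x \times y + \Im(\bar uw),\ wx - uy\bigr) .
\]
Let $a,b$ be orthonormal. After a rotation in their plane we may assume $x \perp y$, and then also $u \perp w$. Because $yx = -x \times y$,
\[
\langle wx,uy\rangle = \langle w,u(x \times y)\rangle = \langle x \times y,\bar uw\rangle .
\]
The mixed terms in $|a \times b|^2$ therefore cancel, and
\begin{align*}
|a \times b|^2 & = |x|^2|y|^2 + |\bar uw|^2 + |x|^2|w|^2 + |u|^2|y|^2 \\
& = 1 - |u|^2|w|^2 + |\bar uw|^2 \leq 1 .
\end{align*}
So $\phi_r$ is a calibration. For a unit vector $y \in \Im\bH$, the map $J_y(x,u) \coloneqq (y \times x,uy)$ is an orthogonal complex structure on $y^\perp \oplus \bH^r$, and $(y,0) \times b = J_yb$. Hence $(y,0) \wedge b \wedge J_yb$ is calibrated for each unit vector $b \in y^\perp \oplus \bH^r$.

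Write $s = s_1 + \bi s_2$ and $\psi \coloneqq 1 + s\bj$, and let $u(s)$ be the second component of \eqref{eq:ruled}. Since $\psi y = \bi\psi$, we have
\[
\partial_1u = F''\psi, \qquad \partial_2u = F''\bi\psi = (\partial_1u)\,y .
\]
Moreover, $\partial_ly = [y,\psi^{-1}\partial_l\psi]$ and $\psi^{-1}\partial_2\psi = y\,\psi^{-1}\partial_1\psi$. This gives $\partial_2y = y\,\partial_1y = y \times \partial_1y$. The partial derivatives of \eqref{eq:ruled} are thus $(y,0)$, $b \coloneqq (t\,\partial_1y,\partial_1u) \neq 0$ and $J_yb$. So the map is a calibrated immersion.

The projection of a tangent plane to $\bH^r$ has image $\C\,F''(s)(1+s\bj)$ and kernel $\R\,(y(s),0)$. Under the independence assumption the images span $\bH^r$, which has dimension at least $8$. A classical $3$-fold either spans at most $7$ dimensions or splits off a line. In the second case a nonzero vector would lie in all tangent planes over some open set. The images for different $s$ meet only in $0$, so this vector would be a multiple of $(y(s),0)$ for an open set of $s$. This is impossible, as $y$ is real analytic with $y(0) = \bi$ and $y(1) = \bk$.
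\end{proof}

\subsection{Calibrated planes}

\begin{proof}[Proof of Theorem~\ref{thm:faces}]
Let $K$ be a nonempty compact real algebraic set. By a theorem of Schm\"udgen \cite{S}, a polynomial that is positive on $K$ agrees on $K$ with a sum of squares of polynomials. Applying this to $C - |x|^2$ for large $C$, and adjoining those polynomials as coordinates, we may assume that $K$ lies in a sphere. The homogenized equations of $K$, including that of the sphere, have no real zeros at infinity. So $K$ is the zero set in real projective space of a single form of even degree. After a Veronese embedding, $K \subset \R P^{r-1}$ is the common zero set of quadratic forms, given by real symmetric matrices $Q_j$.

Let $\cS$ be the space of real symmetric $r \times r$ matrices $S$ with $\tr(SQ_j) = 0$ for all $j$. For a unit vector $w \in \C^r$, the matrix $ww^*$ lies in $\cS$ if and only if the line $[w]$ is real and belongs to $K$. Let $\pi$ be the orthogonal projection from the Hermitian matrices onto $\cS$, and choose $H_1, \dots, H_p \in \cS$ such that
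\begin{equation}
	\label{eq:frame}
\sum_{a=1}^p \tr(H_aS)^2 = |\pi S|^2 \qquad \text{for all Hermitian } S .
\end{equation}
An orthonormal basis of $\cS$ will do. On $X \coloneqq \R^{1+p} \oplus \C^r$ define
\[
\phi \coloneqq \cos\theta\; dt_0 \wedge \omega + \sin\theta \sum_{a=1}^p dt_a \wedge \eta_a, \qquad \eta_a(u,w) \coloneqq \Im(u^*H_aw),
\]
where $\theta > 0$ is small. For unit vectors $\tau \in \R^{1+p}$ and $w \in \C^r$,
\begin{gather*}
\phi(\tau \wedge w \wedge \bi w) = \langle\tau,\tau(w)\rangle, \\
\tau(w) \coloneqq (\cos\theta,\ \sin\theta\, w^*H_1w,\ \dots,\ \sin\theta\, w^*H_pw) .
\end{gather*}
By \eqref{eq:frame} we have $|\tau(w)|^2 = \cos^2\theta + \sin^2\theta\,|\pi(ww^*)|^2 \leq 1$. So $\phi \leq 1$ on such planes, with equality exactly on the planes
\begin{equation}
	\label{eq:face}
\tau(w) \wedge w \wedge \bi w, \qquad [w] \in K .
\end{equation}

To treat all planes, consider $f_0 \coloneqq 1 - dt_0 \wedge \omega$ on $\bG(X,3)$. It is nonnegative, and its zero set $\Sigma$ consists of the planes $e_0 \wedge w \wedge \bi w$. Split a tangent vector $u$ at such a plane into its parts $u'$ and $u''$ with values in $\C^r$ and $\R^{1+p}$. As in \eqref{eq:hessian}, the Hessian of $f_0$ is
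\[
|u(e_0)|^2 + |u''(w)|^2 + |u''(\bi w)|^2 + |u'(\bi w) - \bi u'(w)|^2 ,
\]
which vanishes only on the tangent space of $\Sigma$. For small $\theta$, Lemma~\ref{lem:perturbation} therefore applies to $f \coloneqq 1 - \phi$. In particular, $f$ has a unique minimum point on each closed normal ball.

The circle group acts on $\C^r$ by scalars. It preserves $f$ and fixes $\Sigma$ pointwise, so it fixes each of these minimum points. An invariant $3$-plane either lies in $\R^{1+p}$, where $\phi$ vanishes, or has the form $\tau \wedge w \wedge \bi w$. It follows that $f \geq 0$ everywhere and that the face of $\phi$ is \eqref{eq:face}.

The $3$-vector in \eqref{eq:face} is a polynomial in $ww^*$, and $ww^*$ is recovered linearly from its contraction with $dt_0$. The face is thus biregularly isomorphic to $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:undecidable}]
We first show that the connected submanifolds calibrated by the form $\phi$ just constructed are affine. By \eqref{eq:face}, their projections to $\R^{1+p}$ and $\C^r$ have constant ranks one and two. Locally such a submanifold is therefore the product of a curve and a surface. The vector $\tau(w)$ is tangent to the curve, so it is constant along the surface. Likewise $[w]$ is constant along the curve. Since the $H_a$ span $\cS$, each of $\tau(w)$ and $[w] \in K$ determines the other, and both are constant.

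By \cite{O,BB}, no algorithm decides whether a nonconstant polynomial $P$ with integer coefficients has a rational zero. Let $\tilde P(x_0,x)$ be its homogenization. We use a standard device to pass to a compact set. With further variables $s \in \R$ and $a,b \in \R^4$, define $K$ by
\begin{gather*}
\tilde P(x_0,x) = 0, \qquad (s^2-2)^2 + |a|^2 = x_0^2, \\
x_0^2 + |x|^2 + s^2 + |a|^2 + |b|^2 = 10 .
\end{gather*}
This set lies in a sphere, and it has real points with $x_0 = 0$, $x = 0$, $s = \sqrt2$. At a rational point $x_0 \neq 0$, so $x/x_0$ is a rational zero of $P$. Conversely, a rational zero of $P$ gives a rational point of $K$: take $x_0$ small, take $s$ close to $\sqrt2$, and use Lagrange's four-square theorem.

For this $K$ the construction above can be carried out effectively over $\Q$. To satisfy \eqref{eq:frame}, take an orthogonal rational basis $(B_j)$ of $\cS$, write each $|B_j|^{-2}$ as a sum of four rational squares, and use the corresponding multiples of $B_j$. To choose $\theta$, run through rational points $(\cos\theta,\sin\theta)$ tending to $(1,0)$, and test by Tarski's decision procedure whether $\phi$ is a calibration with face \eqref{eq:face}. The result is a rational form of comass one on $X = \R^d$.

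By the first paragraph, $\phi$ calibrates a closed submanifold of $\R^d/\Z^d$ if and only if one of the planes \eqref{eq:face} is rational. This happens if and only if $K$ has a rational point, that is, if and only if $P$ has a rational zero.
\end{proof}

\end{document}
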